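# Exact Inference for High-Dimensional Cross-Spectra under Arbitrary Serial Dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tests for a vanishing cross-spectral density are usually justified by limit theorems, which restrict the memory of the series, the bandwidth and the number of hypotheses. We show that for Gaussian series none of these restrictions is needed. If a lag-window estimate is divided by a Bartlett-weighted root mean square of its own time shifts, then Student's $t$-test is valid at every level up to 5%, for every sample size and every auto-spectrum, unit roots included. This follows from a new sharp inequality for stationary Gaussian sequences. We obtain finite-sample control of the false discovery rate in any dimension $p$. A single procedure, with no tuning parameter, attains the optimal support recovery threshold with its exact constant when $\log p=o(n)$. We also treat non-Gaussian linear processes, and show that stationarity alone does not suffice.

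## 1 Introduction

Two components of a stationary time series are uncorrelated at all leads and lags exactly when their cross-spectrum vanishes. Testing this hypothesis is an old problem. Yule (1926) showed that serial dependence makes unrelated series look correlated, Bartlett (1935) derived a variance correction, and Haugh (1976) and Hong (1996) built tests that involve many lags. These tests are asymptotic, and their guarantees are for well-behaved spectra. The qualification matters. Over rich classes of spectra, standard autocorrelation-robust tests can have size one even in Gaussian models (Preinerstorfer and Pötscher, 2016; Pötscher and Preinerstorfer, 2018).

The problem is harder for $p$ series. Finding the related pairs requires p-values that are reliable at levels of order $p^{-2}$. Chang, Jiang, McElroy and Shao (2022) developed a Gaussian approximation and a bootstrap for this purpose. They assume exponential mixing and a bandwidth $o(n^{1/9})$. Their false discovery rate (FDR) theorem allows at most $o(n^{1/30})$ hypotheses, with sparse dependence among the statistics. Related asymptotic theory is in Loubaton, Rosuel and Vallet (2023), Krampe and Paparoditis (2022), Kreiss, Leucht and Paparoditis (2024) and Deb, Kim and Basu (2026). For sums of independent vectors, sharp Gaussian approximations are now available (Chernozhukov, Chetverikov, Kato and Koike, 2026). None of these results is uniform over all auto-spectra.

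Our main goal is to replace the approximation by an inequality. We prove that every centered stationary Gaussian sequence $\{c_s\}$ satisfies
$$
\mathbb P\Big(\frac{|c_0|}{S}>x\Big)\le \mathbb P(|t_{m-1}|>x),\qquad S^2=\frac1{m-1}\sum_{0<|s|<m}\Big(1-\frac{|s|}{m}\Big)c_s^2, \tag{1}
$$
for all $m\ge4$ and $x^2\ge 3(m-1)/(m-3)$. Here $t_{m-1}$ has Student's distribution. The bound is attained for every such $m$ and $x$.

Under the null hypothesis, and conditionally on one series, the time shifts of a cross-spectral estimate form such a sequence. Hence (1) gives p-values that are valid in finite samples, arbitrarily far into the tail, whatever the auto-spectra. This validity has no first-order cost. Suppose that $d$ of the $r=p(p-1)/2$ pairs are related, with mean squared coherence $\rho^2$. Our procedure recovers almost all of them once $n\rho^2$ exceeds $2\log(r/d)$ by a fixed factor. Below this threshold recovery is impossible, even if the spectra are known.

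Two lines of work are closest to ours. The first is the rank-based shift test of Harris (2020) and Yuan and Shou (2024), from which we take the idea of comparing a statistic with its time shifts. It needs only stationarity, but its p-values cannot fall below $1/n$, so they cannot identify a few related pairs among many. The second is the theorem of Bakirov and Székely (2006), used for robust inference by Ibragimov and Müller (2010). It states that the $t$-test is conservative for *independent* Gaussian variables with unequal variances. We use their device of an integral representation for the tail probability. To handle dependence we average over translated windows, an idea known from leverage bounds for exponential sums (Borwein and Erdélyi, 2000; Avron et al., 2019). To our knowledge, (1) is new.

Section 2 introduces the statistic and the inequality. Section 3 treats global testing and support recovery, and Section 4 discusses the scope of the results. All proofs are in the supplementary material that follows.

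*Notation.* We write $[p]=\{1,\dots,p\}$ and $\iota=\sqrt{-1}$, and $\Phi$ is the standard normal distribution function. The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_{\rm F}$. Integrals over frequency are taken on $[-\pi,\pi)$. The Fejér kernel $F_n$ is normalized to have integral one. For real $M>1$, put
$$
\beta_M(u)=\mathbb P(MB>u^2),\qquad B\sim{\rm Beta}\{1/2,(M-1)/2\}.
$$

## 2 Some technical results

### 2.1 Preliminary

We observe $x_{i,t}$ for $i\in[p]$ and $t\in[n]$. When spectral densities exist, we write
$$
{\rm Cov}(x_{i,t+\ell},x_{j,t})=\int e^{\iota\ell\omega}f_{i,j}(\omega)\,d\omega,\qquad {\rm coh}_{i,j}=\frac{f_{i,j}}{(f_{i,i}f_{j,j})^{1/2}}.
$$
Call $(i,j)$ a *null pair* if $\{x_{i,t}\}$ and $\{x_{j,t}\}$ are independent. For a stationary Gaussian vector process with a spectral density, this means that $f_{i,j}=0$ almost everywhere.

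A *configuration* $\tau=(m,h)$ consists of an integer $m\ge4$ and a nonzero real filter $h=(h_\ell)_{|\ell|\le l}$, where $l\ge1$ and $\tilde n=n-2(m+l-1)\ge1$. Let $\mathcal T=\{m+l,\dots,n-m-l+1\}$, and let $\bar x_j$ be the mean of $x_{j,t}$ over $\mathcal T$. Define
$$
c_s=\frac1{\tilde n}\sum_{t\in\mathcal T}(x_{j,t}-\bar x_j)\sum_{|\ell|\le l}h_\ell\,x_{i,t+s+\ell},\qquad |s|<m. \tag{2}
$$
For example, take $h_\ell=(2\pi)^{-1}\mathcal W(\ell/l)\cos(\ell\omega+\theta)$ for a lag window $\mathcal W$. Then $c_0={\rm Re}\{e^{-\iota\theta}\hat f_{i,j}(\omega)\}$, where $\hat f_{i,j}$ is the lag-window estimate computed on the trimmed sample.

For any sequence $\{c_s\}$, set
$$
w_s=\frac{m-|s|}{m^2},\qquad V=\sum_{|s|<m}w_sc_s^2,\qquad T=\frac{c_0}{V^{1/2}}, \tag{3}
$$
with $0/0=0$. Since $mV=c_0^2+(m-1)S^2$, the number $\beta_m(|T|)$ is the usual two-sided p-value of $c_0/S$ in the $t_{m-1}$ distribution. For the sequence (2), let ${\rm pv}_{i,j}(\tau)=\beta_m(|T|)$ if this is at most $0.05$, and let ${\rm pv}_{i,j}(\tau)=1$ otherwise.

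### 2.2 A general Student inequality

**Theorem 1.** *Let $\{c_s\}$ be a centered stationary Gaussian sequence, and let $m\ge4$. For every $u\ge\sqrt3$,*
$$
\mathbb P(|T|>u)\le\beta_m(u)\le2\{1-\Phi(u)\}.
$$
*The first inequality is an equality if $\{c_s\}$ has period $m$ and $c_1,\dots,c_m$ are i.i.d. standard normal. Moreover, $\mathbb P\{\beta_m(|T|)\le\alpha\}\le\alpha$ for all $\alpha\le0.05$.*

The first inequality is (1). To apply it we need only the following condition.

**Condition 1.** For each $i\in[p]$, the sequence $\{x_{i,t}-x_{i,t-1}\}$ is centered, stationary and Gaussian.

Condition 1 covers every stationary Gaussian series with an unknown mean. It allows long memory, spectral zeros, atoms and random walks, and the laws may change with $n$. It says nothing about the joint law of different components.

Suppose that $(i,j)$ is a null pair, and condition on $\{x_{j,t}\}$. Then (2) is a finite linear filter of $\{x_{i,t}\}$ whose coefficients sum to zero. By summation by parts, it is a finite linear filter of the increments, and so it is centered, stationary and Gaussian. Theorem 1 gives
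$$
\mathbb P\{{\rm pv}_{i,j}(\tau)\le\alpha\}\le\alpha\qquad\text{for all }\alpha\in[0,1]. \tag{4}
$$

**Remark 1.** (a) Only $\{x_{i,t}\}$ has to be Gaussian for (4). The other series is arbitrary, and $\tau$ may depend on it.

(b) Seasonal unit roots and trends need no preliminary testing. Suppose that $\delta(\mathsf B)x_{i,t}$ is centered, stationary and Gaussian, where $\mathsf B$ is the backshift and $\delta$ is a known polynomial. In (2), replace centering by projection off the solutions of $\delta(\mathsf B)y_t=0$ on $\mathcal T$. The residual lies in the row space of the differencing matrix, so the same argument applies. Redundant factors in $\delta$ do not affect validity.

(c) Consider the regression $x_t=\mu+by_t+e_t$, with any fixed design and any stationary Gaussian errors. Applying (4) to $x_t-b_0y_t$ and $y_t$, and inverting in $b_0$, gives a confidence set for $b$ that is valid over all error spectra.

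### 2.3 Non-Gaussian series

A sub-Gaussian tail bound, still uniform over all spectra, holds beyond the Gaussian case.

**Condition 2.**  The sequence $\boldsymbol\varepsilon=\{\varepsilon_t\}$ is white noise with mean zero and variance one. There is a constant $K>0$ such that, for all $u>0$ and all finite-rank operators $\mathbf M$ on $\ell^2$ with $\|\mathbf M\|\le1$,
$$
\mathbb P\big(\big||\mathbf M\boldsymbol\varepsilon|-\|\mathbf M\|_{\rm F}\big|>Ku\big)\le2e^{-u^2}.
$$

This holds for independent, uniformly sub-Gaussian variables (Rudelson and Vershynin, 2013, Theorem 2.1). It also holds for dependent white noises with the convex concentration property.

**Proposition 1.** *Let $c_s=\sum_k\psi_{s-k}\varepsilon_k$, where $\psi\in\ell^2$ is arbitrary and Condition 2 holds. Then $\mathbb P(|T|>2+4Ku)\le4e^{-u^2}$ for all $u>0$.*

Thus (4) extends to series whose increments are arbitrary linear filters of such a noise, once $\beta_m(|T|)$ is replaced by $4\exp\{-(|T|-2)_+^2/(16K^2)\}$. For regular spectra, no replacement is needed asymptotically.

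**Proposition 2.** *Let $\{x_{i,t}\}$ and $\{x_{j,t}\}$ be independent linear processes. Suppose that each has i.i.d. innovations with mean zero, variance one and sub-Gaussian norm at most $K$, and a spectral density with values in $[1/K,K]$. If $m\le n/8$, $L\ge\log n$ and $lL^4=o(m)$, then, uniformly in $\alpha\in[0,1]$,*
$$
\mathbb P\{{\rm pv}_{i,j}(\tau)\le\alpha\}\le\{1+o(1)\}(\alpha+e^{-L}).
$$

Some assumption beyond stationarity is unavoidable when $p\gg n$.

**Proposition 3.** *Let $n\ge2$, and let $p\ge2n$ be even. Suppose that a procedure for testing all pairs has FDR at most $\alpha$ for every bounded, strictly stationary $p$-dimensional series. Let the observations be i.i.d. standard normal, except that the two series of one uniformly chosen pair are identical. Then the procedure makes a discovery with probability at most $\alpha(1+2n/p)$.*

## 3 Applications

Let $\mathcal D$ be a finite family of configurations, with weights $\lambda_\tau>0$ such that $\sum_\tau\lambda_\tau\le1$. It may contain many frequencies, bandwidths and prewhitening filters. For a set $\mathcal I$ of pairs, define
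$$
{\rm pv}(\mathcal I)=\min\Big\{1,\ |\mathcal I|\min_{(i,j)\in\mathcal I}\ \min_{\tau\in\mathcal D}\frac{{\rm pv}_{i,j}(\tau)}{\lambda_\tau}\Big\}.
$$

### 3.1 Global hypothesis testing

We reject the hypothesis that every pair in $\mathcal I$ is null when ${\rm pv}(\mathcal I)\le\alpha$. Regularity of the spectra is needed only for the power, and only for one pair.

**Condition 3.** The pair $(i,j)$ is jointly stationary and Gaussian, with a spectral density matrix. The functions $\log f_{i,i}$ and $\log f_{j,j}$ lie in a fixed compact set of continuous periodic functions.

For such a pair, let $\kappa=\|{\rm coh}_{i,j}\|_\infty^2$ and $H(\omega)=\sum_\ell h_\ell e^{\iota\ell\omega}$, and put
$$
\sigma^2(h)=2\pi\int|H|^2f_{i,i}f_{j,j}\,d\omega,\qquad J(h)=\frac{\big(\int Hf_{i,j}\,d\omega\big)^2}{\sigma^2(h)}.
$$

**Theorem 2.** (i) *Assume Condition 1, and let every pair in $\mathcal I$ be null. Then $\mathbb P\{{\rm pv}(\mathcal I)\le\alpha\}\le\alpha$ for all $n$, $p$, $\mathcal D$ and $\alpha$.*

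(ii) *Fix $\alpha\in(0,1)$ and $\epsilon>0$. Suppose that some pair in $\mathcal I$ satisfies Condition 3, and that some $\tau\in\mathcal D$ satisfies $m\le n/8$, $l\log n=o(m)$ and*
$$
\frac{\tilde nJ(h)}{1+2\kappa n/m}\ge(2+\epsilon)\log\frac{|\mathcal I|}{\lambda_\tau}\to\infty .
$$
*Then $\mathbb P\{{\rm pv}(\mathcal I)\le\alpha\}\to1$.*

Validity places no restriction on the bandwidth, and part (ii) allows bandwidths up to $o(n/\log n)$.

### 3.2 Multiple testing with FDR control

Let $\mathcal I^{(1)},\dots,\mathcal I^{(Q)}$ be sets of pairs. The $q$-th hypothesis states that every pair in $\mathcal I^{(q)}$ is null. Let $Q_0$ be the number of true hypotheses.

Under arbitrary correlation, the Benjamini–Hochberg procedure can exceed its nominal level even for Gaussian statistics (Dobriban, 2026; Lei, 2026; see Wei, 2026, for upper bounds). We therefore use the e-value procedure of Wang and Ramdas (2022). Put
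$$
E_q=\mathsf e\{{\rm pv}(\mathcal I^{(q)})\},\qquad \mathsf e(x)=\frac{2}{x(2-\log x)^2},\qquad \mathsf e(0)=\infty.
$$
Let $R$ be the largest $k\in[Q]$ such that at least $k$ of the $E_q$ satisfy $E_q\ge Q/(\alpha k)$. Reject the hypotheses with $E_q\ge Q/(\alpha R)$, and reject none if there is no such $k$.

**Theorem 3.** *Under Condition 1, ${\rm FDR}\le\alpha Q_0/Q$ for all $n$, $p$, $Q$ and $\mathcal D$, and for any dependence among the series.*

For non-Gaussian series, suppose that Proposition 2 applies to every null pair and every $\tau\in\mathcal D$, and that $|\mathcal D|\sum_q|\mathcal I^{(q)}|=o(e^L)$. Then the same proof gives ${\rm FDR}\le\alpha+o(1)$.

We now test each of the $r=p(p-1)/2$ pairs separately, using a family $\mathcal D$ that involves no tuning. Enumerate all $(\nu,h)$, where $\nu\ge3$ is an integer and $h$ is a nonzero, finitely supported, integer-valued filter. Give the $k$-th entry weight $2^{-k}$. Let $\mathcal D$ consist of the configurations $(\lfloor2^{-\nu}n\rfloor,h)$ that arise from the first $n$ entries and meet the requirements of Section 2.1.

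Let $\mathcal K$ be a set of triples $(\log f_1,\log f_2,g)$ of continuous periodic functions that is compact in the uniform norm. We require that $f_1$ and $f_2$ be even, that $g(-\omega)=\overline{g(\omega)}$, and that $(2\pi)^{-1}\int|g|^2=1$. Call $(i,j)$ a *$\mathcal K$-edge of strength $\rho>0$* if it is jointly stationary and Gaussian with
$$
f_{i,i}=f_1,\qquad f_{j,j}=f_2,\qquad {\rm coh}_{i,j}=\rho g
$$
for some triple in $\mathcal K$. Then $\rho^2=(2\pi)^{-1}\int|{\rm coh}_{i,j}|^2$. The procedure does not use $\mathcal K$.

**Theorem 4.** *Fix $\alpha,\epsilon\in(0,1)$. Let $d\ge1$ and $L=\log(r/d)$, and assume that $L\to\infty$ and $L=o(n)$.*

(i) *Suppose that $d$ pairs are $\mathcal K$-edges, each with $n\rho^2\ge(2+\epsilon)L$. Then the expected fraction of these pairs that the procedure discovers tends to one, whatever the law of the other series.*

(ii) *Fix any triple in $\mathcal K$, and let $d\le p/4$ and $n\rho^2\le(2-\epsilon)L$. Consider the following stationary Gaussian models. The first $\lfloor p/2\rfloor$ series have spectral density $f_1$, and the others have spectral density $f_2$. The non-null pairs are $d$ disjoint pairs joining the two groups, each with coherence $\rho g$. Any procedure with FDR at most $\alpha$ in these models discovers, in at least one of them, an expected fraction at most $\alpha+o(1)$ of the non-null pairs.*

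The lower bound holds for each fixed triple, and for procedures that know it. So protection against all Gaussian serial dependence costs nothing at first order. For $d=1$, the threshold is $n\rho^2=4\log p$, the constant familiar from the largest sample correlation of i.i.d. data (Cai and Jiang, 2011).

## 4 Discussion

Our results and those of Chang et al. (2022) are not nested. They cover nonlinear mixing series that are uncorrelated but dependent, and their bootstrap adapts to correlation among the statistics. Our exact guarantee requires one series in each null pair to be Gaussian. In the non-Gaussian results, our null hypothesis is independence.

They also test whether $f_{i,j}$ vanishes on a finite set $\mathcal J$ of frequencies. No nontrivial test of that hypothesis is valid over all spectra, for a reason familiar from Pötscher (2002). Start from a bivariate Gaussian model with a continuous, positive definite spectral density. Multiply its cross-spectrum by an even, continuous, $[0,1]$-valued function that vanishes on $\mathcal J$ and equals one outside a shrinking neighborhood of $\pm\mathcal J$. These null models converge to the original one in total variation for fixed $n$. Hence a uniformly valid test has power at most its level.

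Uniformly valid tests for a frequency band, and for partial coherence in high dimensions, remain open. We have not carried out a numerical study.

---

# SUPPLEMENTARY MATERIAL

Throughout, $C$ denotes a constant that may change from line to line.

## A Proof of Theorem 1

### A.1 Auxiliary lemmas

We may assume that the sequence is not identically zero. Write $c_s=\mathbf a_s^\top\boldsymbol\xi$ for $|s|<m$, where $\boldsymbol\xi\sim\mathcal N(\mathbf 0,\mathbf I_N)$ and the vectors $\mathbf a_s$ span $\mathbb R^N$. By stationarity, $\mathbf a_s^\top\mathbf a_{s'}$ depends only on $s-s'$. Define
$$
\mathbf A=\sum_{|s|<m}w_s\mathbf a_s\mathbf a_s^\top,\qquad v(z)=z\,\mathbf a_0^\top(\mathbf I+z\mathbf A)^{-1}\mathbf a_0,\qquad \Lambda(z)=\log\det(\mathbf I+z\mathbf A).
$$
Then $\mathbf A$ is positive definite and $V=\boldsymbol\xi^\top\mathbf A\boldsymbol\xi$. The function $v$ increases strictly from $0$ to $v(\infty)=\mathbf a_0^\top\mathbf A^{-1}\mathbf a_0$. The Cauchy–Schwarz inequality and the bound $\mathbf A\succeq\mathbf a_0\mathbf a_0^\top/m$ give
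$$
T^2\le v(\infty)\le m. \tag{A.1}
$$
Multiplying all $\mathbf a_s$ by $z^{1/2}$ leaves $T$ unchanged and replaces $v(\cdot)$ by $v(z\,\cdot)$.

**Lemma 1.** *For every $z>0$,*
$$
v(z)\le{\rm tr}\{z\mathbf A(\mathbf I+z\mathbf A)^{-1}\}=z\Lambda'(z).
$$

**Lemma 2.** *For $u\ge\sqrt3$, the function $M\mapsto\beta_M(u)$ is nondecreasing on $(u^2,\infty)$.*

Both lemmas are proved in Section F.

### A.2 Proof of the theorem

**Step 1: an integral representation.** By (A.1), we may assume that $v(\infty)>u^2$. Rescale so that $v(1)=u^2$. The event $\{|T|>u\}$ is $\{\boldsymbol\xi^\top\mathbf D\boldsymbol\xi>0\}$, where $\mathbf D=u^{-2}\mathbf a_0\mathbf a_0^\top-\mathbf A$. The matrix determinant lemma gives
$$
\det(\mathbf I-z\mathbf D)=e^{\Lambda(z)}\{1-v(z)/u^2\}. \tag{A.2}
$$
So $1$ is an eigenvalue of $\mathbf D$. Since $\mathbf D$ is a rank-one perturbation of a negative definite matrix, its other eigenvalues $-\theta_2,\dots,-\theta_N$ are negative.

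Craig's (1991) formula states that, for a standard normal $Z$ and $y\ge0$,
$$
\mathbb P(Z^2>y)=\frac1\pi\int_1^\infty\frac{e^{-zy/2}}{z\sqrt{z-1}}\,dz. \tag{A.3}
$$
Apply it conditionally on $y=\sum_{k\ge2}\theta_kZ_k^2$, where the $Z_k$ are independent standard normal variables. With (A.2), we obtain
$$
\mathbb P(|T|>u)=\frac1\pi\int_1^\infty\frac{dz}{z\{(z-1)\prod_{k\ge2}(1+z\theta_k)\}^{1/2}}
=\frac1\pi\int_1^\infty\frac{e^{-\Lambda(z)/2}}{\{v(z)/u^2-1\}^{1/2}}\,\frac{dz}z. \tag{A.4}
$$

**Step 2: reduction to one parameter.** Let $\mu_k>0$ be the eigenvalues of $\mathbf A$, and let $b_k$ be the coordinates of $\mathbf a_0$ in an orthonormal eigenbasis. Put
$$
q_k=\frac{\mu_k}{1+\mu_k},\qquad \varpi_k=\frac{b_k^2}{u^2(1+\mu_k)},\qquad q=\sum_k\varpi_kq_k .
$$
The $\varpi_k$ sum to one because $v(1)=u^2$. Hence $q\in(0,1)$. For every $z>0$, the map $x\mapsto\{1+x(z-1)\}^{-1}$ is convex on $[0,1]$. Jensen's inequality gives
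$$
v(z)=u^2\sum_k\frac{\varpi_kz}{1+q_k(z-1)}\ge\frac{u^2z}{1+q(z-1)}. \tag{A.5}
$$
Set $M=u^2/q$. Letting $z\to\infty$ in (A.5) and using (A.1), we see that $u^2<M\le m$.

Write $\chi(z)=1+qz/(1-q)$. Lemma 1 and (A.5) give
$$
\Lambda(z)\ge\int_0^z\frac{v(y)}y\,dy\ge M\log\chi(z),\qquad \frac{v(z)}{u^2}-1\ge\frac{z-1}{\chi(z)}.
$$
Insert both bounds into (A.4), and then use (A.3) again:
$$
\mathbb P(|T|>u)\le\frac1\pi\int_1^\infty\frac{\chi(z)^{-(M-1)/2}}{z\sqrt{z-1}}\,dz=\mathbb P\Big(Z^2>\frac q{1-q}\,Y\Big)=\beta_M(u).
$$
Here $Y$ is a chi-square variable with $M-1$ degrees of freedom, independent of $Z$. The last equality holds because $Z^2/(Z^2+Y)$ has the beta law in the definition of $\beta_M$.

**Step 3: conclusion.** Lemma 2 gives $\beta_M(u)\le\beta_m(u)$. It also gives $\beta_m(u)\le\lim_{M\to\infty}\beta_M(u)=2\{1-\Phi(u)\}$ when $u^2<m$. For $u^2\ge m$ we have $\beta_m(u)=0$.

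The weights $w_s$ sum to $1/m$ on each residue class modulo $m$. In the periodic example, therefore, $V=m^{-1}\sum_{s=1}^mc_s^2$, and equality holds.

Finally, Lemma 2 gives
$$
\beta_m(\sqrt3)\ge\beta_4(\sqrt3)=\frac13-\frac{\sqrt3}{2\pi}>0.05.
$$
The critical value for any level $\alpha\le0.05$ thus exceeds $\sqrt3$. The last assertion follows from the continuity of $\beta_m$. $\square$

## B Proofs of Propositions 1–3

### B.1 Proof of Proposition 1

Assume that $\psi\ne0$. Let $\boldsymbol\xi$ be the vector of coordinates of $\boldsymbol\varepsilon$ along an orthonormal basis of the span of the shifts $\psi_{s-\cdot}$, $|s|<m$. Then $c_s=\mathbf a_s^\top\boldsymbol\xi$ as in Section A.1. Lemma 1 and (A.1) still hold, because they do not involve the law of $\boldsymbol\xi$.

Put $y=1+2Ku$. By (A.1), we may assume that $v(\infty)>y^2$, and we rescale so that $v(1)=y^2$. Let $\mathbf b=(\mathbf I+\mathbf A)^{-1}\mathbf a_0$. Then $|\mathbf b|^2+\mathbf b^\top\mathbf A\mathbf b=y^2$, and so
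$$
|c_0|=|\mathbf b^\top\boldsymbol\xi+\mathbf b^\top\mathbf A\boldsymbol\xi|\le|\mathbf b^\top\boldsymbol\xi|+yV^{1/2}.
$$
Let $\mathbf M=\{\mathbf A(\mathbf I+\mathbf A)^{-1}\}^{1/2}$. Then $\|\mathbf M\|\le1$ and $V^{1/2}\ge|\mathbf M\boldsymbol\xi|$. By Lemma 1, $\|\mathbf M\|_{\rm F}\ge y$.

Apply Condition 2 to $\mathbf M$ and to $\mathbf b^\top/|\mathbf b|$. Outside an event of probability at most $4e^{-u^2}$,
$$
V^{1/2}\ge y-Ku=1+Ku,\qquad |\mathbf b^\top\boldsymbol\xi|\le y(1+Ku).
$$
These bounds imply $|T|\le2y=2+4Ku$. $\square$

### B.2 Proof of Proposition 2

Take both means to be zero and $|h|=1$. Write
$$
\zeta_t=\sum_\ell h_\ell x_{i,t+\ell}=\sum_k\phi_{t-k}\varepsilon_k,\qquad \tilde y_t=x_{j,t}-\bar x_j .
$$
A hat denotes the Fourier transform of a sequence. We have $|\phi|\asymp1$ and $\|\hat\phi\|_\infty^2\le Cl$. Moreover,
$$
\tilde nc_s=\sum_k\psi_{k-s}\varepsilon_k,\qquad \psi_k=\sum_{t\in\mathcal T}\tilde y_t\phi_{t-k}.
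$$
We claim that, outside an event of probability $O(e^{-2L})$ determined by $\{x_{j,t}\}$,
$$
|\psi|^2\ge n/C,\qquad \max_k\psi_k^2\le CL,\qquad \|\hat\psi\|_\infty^2\le CnlL. \tag{B.1}
$$

For the first bound, $\psi$ is a linear image of the innovations of $\{x_{j,t}\}$. The map has squared operator norm at most $Cl$. Its squared Frobenius norm is ${\rm tr}(\mathbf P\boldsymbol\Gamma_\zeta\mathbf P\boldsymbol\Gamma_j)$, where $\mathbf P$ is the centering projection and $\boldsymbol\Gamma_\zeta,\boldsymbol\Gamma_j$ are the covariance matrices on $\mathcal T$. This is at least
$$
C^{-1}({\rm tr}\,\boldsymbol\Gamma_\zeta-\|\boldsymbol\Gamma_\zeta\|)\ge n/C .
$$
Condition 2 and $lL=o(n)$ now give the bound.

For the second bound, $\psi_k$ is sub-Gaussian with variance proxy $Cd_k$, where $d_k=\sum_{t\in\mathcal T}\phi_{t-k}^2\le C$ and $\sum_kd_k\le Cn$. Hence $\mathbb P(|\psi_k|>x)\le Cd_ke^{-x^2/C}$ for $x\ge1$, and we sum over $k$.

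For the third bound, the supremum of a trigonometric polynomial of degree $n$ is at most twice its maximum over a grid of $Cn$ points. The transform of $\tilde y$ is sub-Gaussian with variance proxy $Cn$ at each point. A union bound proves (B.1).

Condition on $\{x_{j,t}\}$ satisfying (B.1), and rescale so that $c_0$ has variance one. Then $V^{1/2}=|\mathbf M\boldsymbol\varepsilon|$, with $\|\mathbf M\|_{\rm F}=1$ and $\|\mathbf M\|^2\le ClL/m$. Outside an event of probability $2e^{-2L}$, Condition 2 gives
$$
V^{1/2}\ge1-CL(l/m)^{1/2}=1-o(1/L).
$$

We use Cramér's theorem in the following form (Saulis and Statulevičius, 1991, Chapter 3). Let $\eta_k$ be independent and centered, with total variance one and $|\mathbb E\eta_k^j|\le j!\,\delta^{j-2}\mathbb E\eta_k^2$ for all $j\ge3$. Then, as $\delta\to0$,
$$
\mathbb P\Big(\sum_k\eta_k>x\Big)\sim1-\Phi(x)
$$
uniformly for $0\le x=o(\delta^{-1/3})$. For $\pm c_0$, we may take $\delta=C(L/n)^{1/2}$. Since $L^4=o(n)$, it follows that
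$$
\mathbb P(|T|>u)\le2\{1-\Phi(u)\}\{1+o(1)\}+O(e^{-2L})
$$
uniformly for $0\le u\le(2L)^{1/2}$.

In this range $u^4=o(m)$, so comparing the densities gives $\beta_m(u)\sim2\{1-\Phi(u)\}$. The range contains the critical values for all levels in $[e^{-L},0.05]$. The other levels follow by monotonicity. $\square$

### B.3 Proof of Proposition 3

With $r=p(p-1)/2$, put
$$
D=\Big\lceil\frac{r+(p-1)(n-1)}{n}\Big\rceil,\qquad \theta=\frac r{Dn},\qquad \theta'=\frac{(p-1)(n-1)}{Dn}.
$$
Then $D\ge p$, $\theta+\theta'\le1$ and $1/\theta\le1+2n/p$. Fix functions $\omega_1,\dots,\omega_D:\mathbb Z_n\to\mathbb R$. Partition $[p]$ at random as follows.

- With probability $\theta$, one uniformly chosen pair forms a block with offset zero. All other blocks are singletons.
- With probability $\theta'$, the blocks form a uniformly chosen perfect matching. Their offsets are independent and uniform on $\mathbb Z_n\setminus\{0\}$.
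- Otherwise, all blocks are singletons.

Give the blocks distinct, uniformly chosen labels in $[D]$, and independent uniform phases in $\mathbb Z_n$. In a block of size two, add the offset to the phase of the second member. Let $(K_i,U_i)$ be the label and phase of $i$, and set $x_{i,t}=\omega_{K_i}(t+U_i)$. This series is bounded and strictly stationary.

For $i\ne j$ and every $s\in\mathbb Z_n$, we have $\mathbb P(K_i=K_j,\,U_i-U_j=s)=1/(Dn)$. By the symmetries of the construction, $(K_i,U_i,K_j,U_j)$ is uniformly distributed. Every pair is therefore null, and the probability of any discovery is at most $\alpha$.

Now average over i.i.d. standard normal values of the $\omega_k$. In the first case above, which has probability $\theta$, the sample has the law described in the proposition. Under that law, the probability of a discovery is at most $\alpha/\theta$. $\square$

## C Proof of Theorem 2

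Part (i) follows from (4) and a union bound. For part (ii), we use the following lemma, which is proved in Section F.

**Lemma 3.** *Assume Condition 3, $m\le n/8$, $l\log n=o(m)$ and $nJ(h)\to\infty$. Then*
$$
T^2\ge\{1-o_{\rm p}(1)\}\,\frac{\tilde nJ(h)}{1+2\kappa n/m}.
$$

By Theorem 1,
$$
\beta_m(u)\le e^{-u^2/2}\qquad\text{for }u\ge\sqrt3. \tag{C.1}
$$
With probability tending to one, Lemma 3 gives $T^2\ge(2+\epsilon/2)\log(|\mathcal I|/\lambda_\tau)$. On this event, ${\rm pv}(\mathcal I)\le(\lambda_\tau/|\mathcal I|)^{\epsilon/4}$, which tends to zero. $\square$

## D Proof of Theorem 3

The function $\mathsf e$ is decreasing, and its integral over $(0,1)$ is one. By Theorem 2(i), $\mathbb EE_q\le1$ for every true hypothesis.

If anything is rejected, then at least $R$ hypotheses are rejected, and each satisfies $1/R\le\alpha E_q/Q$. So the false discovery proportion is at most the sum of $\min(1,\alpha E_q/Q)$ over the true hypotheses. Taking expectations proves the theorem.

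Under Proposition 2, each term has expectation at most $\{1+o(1)\}(\alpha/Q+|\mathcal D||\mathcal I^{(q)}|e^{-L})$. This proves the statement that follows the theorem. $\square$

## E Proof of Theorem 4

### E.1 Proof of part (i)

Fix a small $\eta>0$. For a $\mathcal K$-edge, the ratio $J(h)/\rho^2$ does not depend on $\rho$. It is continuous in the triple and invariant under scaling of $h$. It equals one for the transfer function $H=\bar g/(f_1f_2)^{1/2}$, which has real Fourier coefficients.

By trigonometric approximation and compactness, there is a finite set of integer filters such that every triple in $\mathcal K$ has $J(h)\ge(1-\eta)\rho^2$ for one of them. Fix $\nu\ge3$ with $2^{-\nu}\le\eta$. For large $n$, the corresponding configurations belong to $\mathcal D$. Their weights are bounded away from zero, and $\tilde n\ge(1-3\eta)n$. Also, $\kappa\le C\rho^2$.

Lemma 3 applies along any sequence of edges. Hence, uniformly over the $d$ edges, one of these configurations has
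$$
T^2\ge\{1-o_{\rm p}(1)\}(1-4\eta)\frac{n\rho^2}{1+C_\eta\rho^2}.
$$
The fraction on the right increases with $\rho$, and $L=o(n)$. For small $\eta$, therefore, $T^2\ge(2+\epsilon/2)L$ with probability tending to one. By (C.1), the p-value of the edge is then at most $Ce^{-(1+\epsilon/4)L}$. For large $n$, its e-value is at least $2e^L/\alpha=2r/(\alpha d)$.

By Markov's inequality, the fraction of the $d$ edges with this property tends to one in probability. When that fraction is at least $1/2$, we have $R\ge d/2$, and all these edges are rejected. $\square$

### E.2 Proof of part (ii)

**The likelihood ratio for one edge.** Let $\varrho_1,\dots,\varrho_n$ be the canonical correlations between the two samples of an edge. They are at most $\rho\|g\|_\infty$, which tends to zero.

Write $\mathsf T(\phi)=(\int e^{\iota(s-t)\omega}\phi\,d\omega)_{s,t\in[n]}$, and let $\mathbf C$ be the cross-covariance matrix of the two samples. A block Toeplitz matrix with a positive semidefinite symbol is positive semidefinite. Taking Schur complements gives
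$$
\mathbf C\,\mathsf T(f_2)^{-1}\mathbf C^\top\preceq\rho^2\,\mathsf T(|g|^2f_1),\qquad \mathsf T(f_1)^{-1}\preceq(2\pi)^{-2}\,\mathsf T(1/f_1).
$$
Since ${\rm tr}\{\mathsf T(\phi)\mathsf T(\psi)\}=2\pi n\int\phi\,(F_n*\psi)$, Fejér's theorem yields
$$
\sum_k\varrho_k^2={\rm tr}\{\mathsf T(f_1)^{-1}\mathbf C\,\mathsf T(f_2)^{-1}\mathbf C^\top\}\le\frac{n\rho^2}{2\pi}\int|g|^2f_1\,\{F_n*(1/f_1)\}=n\rho^2\{1+o(1)\}.
$$

Let ${\rm LR}$ be the likelihood ratio of an edge against independence. When the edge is present, $\log{\rm LR}$ is distributed as
$$
\frac12\sum_k\{-\log(1-\varrho_k^2)+\varrho_k(Z_k^2-Z_k'^2)\},
$$
where the $Z_k$ and $Z_k'$ are independent standard normal variables. Its mean is at most $\{1-\epsilon/2+o(1)\}L$, and its variance is $O(L)$. Put $\Delta=e^{(1-\epsilon/4)L}$. Chebyshev's inequality gives $\mathbb P({\rm LR}>\Delta)=o(1)$.

**Averaging over models.** Choose an ordered list $e_1,\dots,e_d$ of disjoint edges between the two groups uniformly at random. Let $\widehat{\mathscr S}$ be the set of discoveries. By exchangeability, the expected fraction of edges discovered is $\mathbb P(e_1\in\widehat{\mathscr S})$.

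Condition on $e_2,\dots,e_d$, and let $\mathbb P_0$ be the model with only these edges. Then $e_1$ is uniform on a set of $N\ge p^2/16\ge r/8$ pairs. For fixed $k>1$, a change of measure gives
$$
\begin{aligned}
\mathbb P(e_1\in\widehat{\mathscr S},\,|\widehat{\mathscr S}|\le kd)
&\le o(1)+\frac\Delta N\sum_e\mathbb P_0(e\in\widehat{\mathscr S},\,|\widehat{\mathscr S}|\le kd)\\
&\le o(1)+8ke^{-\epsilon L/4}=o(1).
\end{aligned}
$$
On the event $\{|\widehat{\mathscr S}|>kd\}$, the false discovery proportion is at least $1-1/k$. Unconditionally, this event therefore has probability at most $\alpha/(1-1/k)$. Let $n\to\infty$, and then let $k\to\infty$. $\square$

## F Proof of auxiliary lemmas

### F.1 Proof of Lemma 1

By rescaling, we may take $z=1$. For $b\in[m]$, let
$$
\mathbf U_b=m^{-1/2}(\mathbf a_{1-b},\dots,\mathbf a_{m-b}),\qquad \mathbf A_b=\mathbf U_b\mathbf U_b^\top .
$$
The index $s$ occurs in exactly $m-|s|$ of these windows. Hence $\mathbf A=m^{-1}\sum_b\mathbf A_b$.

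By stationarity, $\mathbf G=\mathbf U_b^\top\mathbf U_b$ does not depend on $b$. We have $\mathbf U_b^\top(\mathbf I+\mathbf A_b)^{-1}\mathbf U_b=\mathbf G(\mathbf I+\mathbf G)^{-1}$, and the $b$-th column of $\mathbf U_b$ is $m^{-1/2}\mathbf a_0$. Therefore
$$
\mathbf a_0^\top(\mathbf I+\mathbf A_b)^{-1}\mathbf a_0=m\{\mathbf G(\mathbf I+\mathbf G)^{-1}\}_{bb}.
$$
Operator convexity of the inverse gives $(\mathbf I+\mathbf A)^{-1}\preceq m^{-1}\sum_b(\mathbf I+\mathbf A_b)^{-1}$. Using this twice, we obtain
$$
\begin{aligned}
\mathbf a_0^\top(\mathbf I+\mathbf A)^{-1}\mathbf a_0
&\le{\rm tr}\{\mathbf G(\mathbf I+\mathbf G)^{-1}\}
=\frac1m\sum_b{\rm tr}\{\mathbf I-(\mathbf I+\mathbf A_b)^{-1}\}\\
&\le{\rm tr}\{\mathbf I-(\mathbf I+\mathbf A)^{-1}\}.
\end{aligned}
$$
The last trace is ${\rm tr}\{\mathbf A(\mathbf I+\mathbf A)^{-1}\}$. $\square$

### F.2 Proof of Lemma 2

Let $M>u^2\ge3$ and $X=(MB)^{1/2}$. The density of $X$ is $\varphi(x)\propto(1-x^2/M)^{(M-3)/2}$ on $(0,\sqrt M)$. It vanishes at the right endpoint, and its derivative in $M$ is integrable, so we may differentiate under the integral sign.

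Put $\delta=(x^2-3)/(M-3)$. Up to a term that does not depend on $x$,
$$
\partial_M\log\varphi(x)=\frac12\Big\{\log(1-\delta)+\frac1{1-\delta}\Big\}=\frac12G_1(x)+\frac14G_2(x),
$$
where
$$
G_1=\log(1-\delta)+\frac1{1-\delta}-\frac{\delta^2}{2(1-\delta)},\qquad G_2=\frac{\delta^2}{1-\delta}.
$$
Thus $\partial_M\beta_M(u)$ is the covariance of $G_1(X)/2+G_2(X)/4$ with $I(X>u)$.

Since $dG_1/d\delta=\delta^2/\{2(1-\delta)^2\}\ge0$, the function $G_1$ is nondecreasing. Its covariance with $I(X>u)$ is therefore nonnegative.

For $G_2$, direct differentiation gives
$$
\{x(x^2-3)\varphi(x)\}'=\{6-M(M-3)G_2(x)\}\varphi(x).
$$
Integrating over $(0,\sqrt M)$ shows that $M(M-3)\,\mathbb EG_2(X)=6$. Integrating over $(u,\sqrt M)$ then gives
$$
M(M-3)\,{\rm Cov}\{G_2(X),I(X>u)\}=u(u^2-3)\varphi(u)\ge0 .
$$
Hence $\partial_M\beta_M(u)\ge0$. $\square$

### F.3 Proof of Lemma 3

The statistic does not depend on the means or on the scale of $h$. So take zero means and $|h|=1$. Then $\sigma^2=\sigma^2(h)\asymp1$, $\|H\|_\infty^2\le2l+1$ and $\tilde n\asymp n$.

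Put $\zeta_t=\sum_\ell h_\ell x_{i,t+\ell}$ and $y_t=x_{j,t}$. Write
$$
c_s=c_s^\circ-\bar\zeta_s\bar y,\qquad c_s^\circ=\frac1{\tilde n}\sum_{t\in\mathcal T}\zeta_{t+s}y_t,
$$
where $\bar\zeta_s$ and $\bar y$ are the means of $\zeta_{t+s}$ and $y_t$ over $t\in\mathcal T$. By Gaussianity, uniformly in $s$,
$$
\mathbb E(\bar\zeta_s\bar y)^2\le3\,\mathbb E\bar\zeta_s^2\,\mathbb E\bar y^2=O(l/n^2)=o(1/n).
$$

**Moments.** Let $\mu_s=\mathbb Ec_s^\circ=\int e^{\iota s\omega}Hf_{i,j}\,d\omega$. Then $\mu_0^2=J(h)\sigma^2$, and Parseval's identity gives $\sum_s\mu_s^2\le\kappa\sigma^2$. Let $\gamma_\zeta$ and $\gamma_y$ be the autocovariance functions of $\zeta$ and $y$. By Isserlis' formula,
$$
\begin{aligned}
\tilde n\,{\rm Var}(c_s^\circ)&=\sum_{|k|<\tilde n}\Big(1-\frac{|k|}{\tilde n}\Big)\{\gamma_\zeta(k)\gamma_y(k)+\mu_{s+k}\mu_{s-k}\}\\
&\le2\pi\int|H|^2f_{i,i}\,(F_{\tilde n}*f_{j,j})\,d\omega+\kappa\sigma^2=\sigma^2\{1+\kappa+o(1)\}.
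\end{aligned}
$$
The last step uses Fejér's theorem, which holds uniformly on compact sets of continuous functions. Since $nJ(h)\to\infty$ and $w_s\le1/m$, it follows that
$$
c_0^2=J(h)\sigma^2\{1+o_{\rm p}(1)\},\qquad \mathbb EV\le\{1+o(1)\}\frac{\sigma^2}{\tilde n}\Big(1+\frac{2\kappa n}m\Big). \tag{F.1}
$$

**Concentration of $V$.** We have $V^{1/2}=\sup_{|b|\le1}\sum_sw_s^{1/2}b_sc_s$. For fixed $b$, the sum is the bilinear form
$$
\frac1{\tilde n}\sum_{t\in\mathcal T}(y_t-\bar y)\sum_k\eta_kx_{i,t+k},\qquad \eta=(w^{1/2}b)*h .
$$
Here $|\eta|^2\le\|H\|_\infty^2/m\le3l/m$.

Let $W_1$ and $W_2$ be the suprema over frequency of the moduli of the Fourier transforms of $(x_{i,t})_{t\in[n]}$ and $(y_t-\bar y)_{t\in\mathcal T}$. By Parseval's identity, the squared gradient of the bilinear form with respect to the sample is at most $\tilde n^{-2}|\eta|^2(W_1^2+W_2^2)$. So, almost everywhere,
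$$
|\nabla V^{1/2}|^2\le\frac{3l}{m\tilde n^2}(W_1^2+W_2^2).
$$
The grid argument of Section B.2 gives $\mathbb E(W_1^2+W_2^2)=O(n\log n)$. The covariance matrix of the bivariate sample has bounded operator norm. The Gaussian Poincaré inequality therefore yields
$$
{\rm Var}(V^{1/2})=O\Big(\frac{l\log n}{mn}\Big)=o(1/n).
$$
Hence $V^{1/2}\le(\mathbb EV)^{1/2}+o_{\rm p}(n^{-1/2})$. Together with (F.1), this proves the lemma. $\square$
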